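\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Ex}{Example}[section]
\newtheorem{Def}[Ex]{Definition}
\newtheorem{Not}[Ex]{Notation}
\newtheorem{Rem}[Ex]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Ex]{Theorem}
\newtheorem{Prop}[Ex]{Proposition}
\newtheorem{Lem}[Ex]{Lemma}
\newtheorem{Cor}[Ex]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Hom}{Hom}
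\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Holonomy of Frobenius split varieties]{The holonomy of Frobenius split varieties with numerically trivial canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tangent sheaf of a normal projective Frobenius split variety with numerically trivial canonical class has a holonomy group scheme. We prove that it is smooth and that its identity component acts on the composition factors of the tangent space as a product of special linear and symplectic groups. This gives the dichotomy between Calabi--Yau and symplectic varieties in every dimension and every positive characteristic.
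\end{abstract}
\maketitle

\section{Introduction}
Fix an algebraically closed field $k$ of characteristic $p>0$ and a normal projective $k$-variety $X$ of dimension $n\geq2$ with numerically trivial canonical class. Assume that $X$ is \emph{$F$-split}, which means that
\[\cO_X\hookrightarrow\cO_X^{1/p}\]
has an $\cO_X$-linear retraction. If $K_X\sim0$, such varieties are also called weakly ordinary. The tangent sheaf $T_X$ generates a Tannakian category of semistable sheaves, whose group is the \emph{holonomy group scheme}
\[\Hol(X)\subset\GL(V),\qquad\dim V=n.\]
For a complex manifold, the corresponding group \cite{BK08} is the complexified holonomy group of a Ricci-flat metric. By the theorems of Yau, de Rham and Berger, its identity component is a product of special linear and symplectic groups. This is the infinitesimal part of the Beauville--Bogomolov decomposition \cite{Bea83}, and the reason why the non-abelian factors are either Calabi--Yau or symplectic. It was extended to klt varieties by Greb, Guenancia and Kebekus \cite{GGK19}. The problem treated here is to find and prove this classification in characteristic $p$.

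Patakfalvi and Zdanowicz \cite{PZ19} proved a weak decomposition theorem, which splits off an abelian variety from a cover of a strongly $F$-regular $X$. They leave the other factor undecomposed, and point out that the finer theorem rests on K\"ahler--Einstein metrics, for which no algebraic substitute is known. For smooth $X$, strong semistability of $T_X$ is deduced in \cite{PZ21} from work of Langer \cite{Lan15}. The flat case is due to Mehta and Srinivas \cite{MS87} and to Ejiri and Yoshikawa \cite{EY23}: if $X$ is smooth and $T_X$ is numerically flat, then $X$ is an \'etale quotient of an abelian variety. We know of no published classification of the holonomy for $n\geq3$, even for smooth $X$ and large $p$.

Our main result, Theorem \ref{main}, states that $\Hol(X)$ is smooth and that the image of its identity component on the nontrivial composition factors $V_1,\ldots,V_r$ of $V$ is
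\[G_1\times\cdots\times G_r,\qquad G_j=\SL(V_j)\ \text{ or }\ G_j=\Symp(V_j).\]
There is no condition on $p$, on $n$, or on the singularities of $X$. In particular, if $T_X$ remains stable on all quasi-\'etale covers, then one such cover is Calabi--Yau or irreducible symplectic. An example shows that the holonomy can be $\mathbb{G}_a$, so the passage to composition factors is necessary. The theorem concerns the tangent sheaf, and we do not prove that a cover of $X$ is a product.

In place of a metric we use the algebra $\cO_X^{1/p}$. It is a bundle of truncated polynomial algebras, and the cotangent sheaf is recovered from it by an equivariant form of Cartier's Theorem, as described by Severitt \cite{Sev12}. We study the holonomy group of this bundle. The Frobenius splitting forces its Lie algebra to contain a torus acting transitively on the fiber. The root vectors of this torus then produce endomorphisms of rank one of the cotangent space. The step concerning the torus holds for arbitrary restricted Lie algebras, and we present it in terms of \emph{split actions}. That endomorphisms of rank one single out $\SL$ and $\Symp$ is familiar from Cartan's theory of infinite Lie pseudogroups, see \cite{KN65}. For trivial $T_X$, the Tannakian properties of Frobenius direct images were studied in \cite{BPS11}.

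\section{Basic Properties}
We keep $X$ as above and choose an ample divisor $L$. Degrees and slopes are defined by $\deg E=c_1(E)\cdot L^{n-1}$. Of the numerical triviality of $K_X$ we only use $\deg K_X=0$. Sheaves which agree outside codimension two are identified. Thus tensor products, pullbacks, torsion free quotients and the sheaves $\Omega^i_X$ always stand for their reflexive hulls. We write $F$ for the absolute Frobenius and $\K$ for an algebraic closure of $k(X)$. A sheaf $E$ is \emph{strongly (semi)stable} if all $F^{e\ast}E$ are slope (semi)stable. For a group scheme $G$, we write $G^{\circ}$ for the identity component.

We use the following results of Ramanan and Ramanathan and of Langer, see \cite{RR84} and \cite[Theorems 6.1 and 2.7]{Lan04}.
\begin{Thm}\label{langer}
\begin{enumerate}
\item Tensor products of strongly semistable sheaves are strongly semistable.
\item For each torsion free sheaf $E$ there is an $e\geq0$ such that the Harder--Narasimhan quotients of $F^{e\ast}E$ are strongly semistable.
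\end{enumerate}
\end{Thm}
In \cite{Lan04} the variety is smooth and the polarization is nef. The normal case follows by taking a generically \'etale alteration \cite{dJ96}, since Harder--Narasimhan filtrations commute with separable generically finite pullback.

A \emph{foliation} is a saturated subsheaf $\cG\subset T_X$ which is closed under brackets and $p$-th powers.
\begin{Lem}\label{foliation}
Every foliation $\cG$ on $X$ has $\deg\cG\leq0$.
\end{Lem}
\begin{proof}
The functions killed by $\cG$ define a normal variety $Y$ and a factorization $X\xrightarrow{g}Y\xrightarrow{h}X^{(1)}$ of the relative Frobenius. By \cite[\S3]{Eke87},
\[K_X\sim g^{\ast}K_Y+(p-1)c_1(\cG).\]
The splitting restricts to a nonzero map $h_{\ast}\cO_Y\rightarrow\cO_{X^{(1)}}$. By duality for $h$, the class $K_Y-h^{\ast}K_{X^{(1)}}$ is effective. Its pullback to $X$ is $(1-p)(K_X+c_1(\cG))$, which therefore has nonnegative degree.
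\end{proof}
The next proof is the usual argument with the second fundamental form, as in \cite{Lan04}, \cite{Lan15}. Lemma \ref{foliation} takes the place of bend and break.
\begin{Prop}\label{semistable}
Every semistable sheaf on $X$ is strongly semistable, and $T_X$ is semistable.
\end{Prop}
\begin{proof}
Let $E$ be semistable and take $e$ minimal in Theorem \ref{langer}(2). Suppose $e\geq1$, and let $\nabla$ be the canonical connection of $E'=F^{\ast}(F^{(e-1)\ast}E)$. If $\nabla$ preserved the Harder--Narasimhan filtration of $E'$, then Cartier descent \cite[Theorem 5.1]{Kat70} would give a filtration of $F^{(e-1)\ast}E$ with strongly semistable quotients of decreasing slopes. This contradicts the choice of $e$. So for some step $N$ of the filtration, the map
\[T_X\rightarrow\mathcal{H}om(N,E'/N)\]
induced by $\nabla$ is nonzero. Its kernel $\cG$ is a foliation, since the curvature and the $p$-curvature of $\nabla$ vanish. By Theorem \ref{langer}(1), the target is an iterated extension of semistable sheaves of negative slope. Hence $\deg(T_X/\cG)<0$ and $\deg\cG>0$, contrary to Lemma \ref{foliation}. Thus $e=0$.

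Suppose that $T_X$ is not semistable. Let $\cG\neq0$ be the step of its Harder--Narasimhan filtration which collects the positive slopes. By the first part, all slopes of $\cG\otimes\cG$ and of $F^{\ast}\cG$ are positive. So the maps from these sheaves to $T_X/\cG$ given by the bracket and the $p$-th power vanish. Again $\cG$ is a foliation of positive degree, which is impossible.
\end{proof}

Let $\cC(X)$ be the category of semistable reflexive sheaves of degree $0$, including the zero sheaf. The image of a morphism in $\cC(X)$ and its saturation both have degree $0$, so they agree in codimension one. Hence the morphism is a map of vector bundles of constant rank outside codimension two, and its kernel and cokernel lie in $\cC(X)$. By Proposition \ref{semistable}, $\cC(X)$ is a rigid abelian tensor category. We have $\End(\cO_X)=k$, and the geometric generic fiber $E\mapsto E_{\K}$ is a fiber functor.

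For $E\in\cC(X)$, let $\langle E\rangle$ be the full subcategory generated by $E$ under sums, tensor products, duals and subquotients. It has a fiber functor $\omega$ over $k$, unique up to isomorphism, and $\omega(-)\otimes_k\K$ is isomorphic to $(-)_{\K}$ as a tensor functor \cite[1.12, 6.20]{Del90}.
\begin{Def}
The \emph{holonomy group scheme} $\Hol(E)\subset\GL(\omega(E))$ is the Tannakian group of $\langle E\rangle$. We put $\Hol(X):=\Hol(T_X)$.
\end{Def}
Compare \cite{BK08} and \cite{BP08}. For $E'\in\langle E\rangle$, the group $\Hol(E')$ is the image of $\Hol(E)$ in $\GL(\omega(E'))$, and
\[H^0(X,E')=\omega(E')^{\Hol(E)}.\]
Stable sheaves correspond to irreducible representations and polystable sheaves to semisimple ones.

A \emph{quasi-\'etale cover} is a finite surjection $f:Y\rightarrow X$ from a normal variety which is \'etale in codimension one. We polarize $Y$ by $f^{\ast}L$. Then $\deg K_Y=0$, and $Y$ is $F$-split, as a splitting pulls back to the \'etale locus and extends by normality.
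\begin{Lem}\label{covers}
For every quasi-\'etale cover $f:Y\rightarrow X$, the group $\Hol(Y)$ is an open subgroup of $\Hol(X)$. There is a Galois quasi-\'etale cover with $\Hol(Y)=\Hol(X)^{\circ}$.
\end{Lem}
\begin{proof}
Both $f^{\ast}$ and $f_{\ast}$ preserve semistable sheaves of degree $0$. For $f_{\ast}$, note that $f_{\ast}E$ becomes a sum of pullbacks of $E$ on a Galois closure. So $\cC(Y)$ is the category of $f_{\ast}\cO_Y$-modules in $\cC(X)$. Put $G=\Hol(T_X\oplus f_{\ast}\cO_Y)$. The algebra $\omega(f_{\ast}\cO_Y)$ is \'etale with invariants $k$, hence equal to $k[G/G']$ for an open subgroup $G'$. Its $G$-equivariant modules are the representations of $G'$, and they form a full subcategory of $\cC(Y)$ closed under subquotients. Thus $\Hol(Y)$ is the image of $G'$ in $\Hol(X)$.

Conversely, the functions on $\Hol(X)/\Hol(X)^{\circ}$ correspond to a reflexive algebra $\cB$ with nondegenerate trace form and $H^0(X,\cB)=k$. Then $Y=\Spec\cB$ is a quasi-\'etale cover with $G'=\Hol(X)^{\circ}$. Right translations make it Galois.
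\end{proof}

\section{Split Actions}
In this section $R$ is a finite dimensional commutative local $k$-algebra with maximal ideal $\fn$, and $\fg\subset\Der_k(R)$ is a restricted Lie subalgebra. We write $f(0)$ for the residue class of $f\in R$.
\begin{Def}
The action of $\fg$ on $R$ is \emph{split} if
\begin{enumerate}
\item $\fn$ contains no nonzero $\fg$-stable subspace, and
\item there is a linear form $\lambda:R\rightarrow k$ with $\lambda(1)=1$ and $\lambda(\fg R)=0$.
\end{enumerate}
\end{Def}
Condition (1) says that $0$ and $R$ are the only $\fg$-stable ideals. Condition (2) is the counterpart of the notion of a splitting subgroup in \cite{SSV24}.
\begin{Ex}\label{torus}
Let $\Lambda=\F_p^s$, and let $R=k[\Lambda]$ be the group algebra, with basis $z^m$ for $m\in\Lambda$. Each $a\in\ft:=\Hom(\Lambda,k)$ defines a derivation
\[\partial_a z^m=\langle m,a\rangle z^m.\]
This makes $\ft$ a \emph{torus}, that is, a commutative restricted subalgebra of semisimple elements. Its action is split, with $\lambda$ the coefficient of $z^0$. Moreover $\Der_k(R)=R\otimes_k\ft$.
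\end{Ex}
Every split action contains this one.
\begin{Prop}\label{split}
Assume that the action of $\fg$ on $R$ is split. Then there is an isomorphism $R\cong k[\Lambda]$ as in Example \ref{torus} under which
\[\fg=\ft\oplus\bigoplus_{m\neq0}\{z^m\partial_a\mid a\in N_m\}\]
for subspaces $N_m\subset\ft$ with $\langle m,N_m\rangle=0$.
\end{Prop}
For the regular action of a group scheme of height one, this is Hochschild's theorem that only tori have a semisimple restricted enveloping algebra \cite{Hoc54}. The proof is prepared by three Lemmas, in which the action is assumed to be split.
\begin{Lem}\label{nilpotent}
If $y\in\fg$ and $f\in R$ satisfy $y^pf=0$, then $yf\in\fn$.
\end{Lem}
\begin{proof}
We may assume $f\in\fn$. Suppose that $yf$ is a unit. By the Leibniz rule,
\[w:=y^{p-1}(f^{p-1})\equiv(p-1)!\,(yf)^{p-1}\mod fR,\]
so $w$ is a unit. As $y^p$ is a derivation which kills $f$, we have $yw=0$. Hence $1=y(w^{-1}y^{p-2}(f^{p-1}))$ lies in $\fg R$, which contradicts $\lambda(1)=1$.
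\end{proof}
\begin{Not}
Fix $q=p^{\nu}\geq\dim R$. Then $x^q$ is semisimple for every $x\in\fg$. Put
\[R_x:=\Ker(x^q),\qquad\fg_x:=\{y\in\fg\mid[x^q,y]=0\}.\]
Let $\fg^{\mathrm{reg}}\subset\fg$ be the dense open set on which $\dim R_x$ and $\dim\fg_x$ are both minimal. Consider the closed subschemes
\[Z:=\{(x,y,f)\mid x^qf=0\},\qquad Z':=\{(x,y,f)\mid x^qf=0,\ [x^q,y]=0\}\]
of $\fg^{\mathrm{reg}}\times\fg\times R$. They are vector bundles over $\fg^{\mathrm{reg}}$, and in particular reduced. For $e\geq0$ define a morphism to $R$ by
\[\Phi_e(x,y,f):=y^{p^e}f.\]
\end{Not}
The following Lemma plays the role that generic stabilizers have in \cite{Skr02}.
\begin{Lem}\label{spread}
Let $S$ be $Z$ or $Z'$. If $\Phi_e(S(k))\subset\fn$, then $\Phi_e$ vanishes on $S$.
\end{Lem}
\begin{proof}
Let $W\subset\fn$ be the span of $\Phi_e(S(k))$. As $S$ is reduced, $\Phi_e$ factors through $W$. So it maps $S(k[\epsilon])$ into $W\otimes k[\epsilon]$, where $\epsilon^2=0$. Let $\xi\in\fg$ and $\gamma=1+\epsilon\xi$. For $(x,y,f)\in S(k)$, the triple $(\gamma x\gamma^{-1},\gamma y\gamma^{-1},\gamma f)$ lies in $S(k[\epsilon])$, and its image is $\gamma\Phi_e(x,y,f)$. Hence $\xi W\subset W$, and $W=0$ by condition (1).
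\end{proof}
\begin{Lem}\label{fitting}
The morphism $\Phi_{\nu}$ vanishes on $Z'$.
\end{Lem}
\begin{proof}
Let $x\in\fg^{\mathrm{reg}}$. Both summands of $R=R_x\oplus x^qR$ are stable under $\fg_x$, and $x\in\fg_x$ is invertible on the second. So all $y$ in a dense open subset of $\fg_x$ are invertible on $x^qR$. For these we have $R_y\subset R_x$, and $R_y=R_x$ by minimality. Thus $y^q$ kills $R_x$ for a dense set of $y\in\fg_x$, and then for all of them.
\end{proof}
\begin{proof}[Proof of \ref{split}]
Assume that $\Phi_{e+1}$ vanishes on $Z'$. Lemma \ref{nilpotent} applied to $y^{p^e}$ gives $\Phi_e(Z'(k))\subset\fn$, so $\Phi_e$ vanishes on $Z'$ by Lemma \ref{spread}. Starting from Lemma \ref{fitting}, we arrive at $e=0$. That is, $\fg_x$ kills $R_x$ for all $x\in\fg^{\mathrm{reg}}$.

Now let $(x,y,f)\in Z(k)$, and write $y=\sum_cy_c$ with $y_c\in\fg$ and $[x^q,y_c]=cy_c$. Then $[x^q,y_c^p]=pc\,y_c^p=0$. So $y_c^p\in\fg_x$ and $y_c^pf=0$. By Lemma \ref{nilpotent} each $y_cf$ lies in $\fn$, and so does $yf$. By Lemma \ref{spread}, $\Phi_0$ vanishes on $Z$. Thus all of $\fg$ kills $R_x$, and condition (1) gives $R_x\cap\fn=0$.

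We have found a semisimple derivation $h=x^q\in\fg$ with kernel $k$. The radical of the bilinear form $\lambda(fg)$ is a proper $\fg$-stable ideal, hence zero. So for each eigenvector $f$ of $h$ there is an eigenvector $g$ with $\lambda(fg)\neq0$. As $\lambda$ vanishes on $hR$, the eigenvalue of $fg$ is $0$. Hence $fg\in k^{\times}$, and $f$ is a unit. It follows that the eigenvalues of $h$ form a finite additive subgroup $\Lambda\subset k$ and that all eigenspaces are lines. Let $z^m$ be the eigenvector for $m$ with $z^m(0)=1$. Then $z^mz^{m'}=z^{m+m'}$ and $R=k[\Lambda]$.

The derivation $h^{p^i}$ corresponds to the element $m\mapsto m^{p^i}$ of $\ft$. These elements span $\ft$, because the Moore determinant of an $\F_p$-basis of $\Lambda$ is nonzero. So $\ft\subset\fg$, and the asserted decomposition is that into weight spaces for $\ad\ft$. For $a\in N_m$ we get
\[0=\lambda(z^m\partial_az^{-m})=-\langle m,a\rangle.\qedhere\]
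\end{proof}

\section{The Holonomy of the Frobenius Morphism}
We return to $X$ and consider the algebra
\[\cA:=\cO_X^{1/p}.\]
On the smooth locus, $F^{\ast}\cA$ is filtered by the powers of the ideal of the diagonal, and the quotients are the truncated symmetric powers of $\Omega_X^1$, see \cite[\S3]{Sun08}. These are quotients of tensor powers of $\Omega^1_X$, and their determinants are powers of the canonical sheaf. By Proposition \ref{semistable} they are semistable of degree $0$. Hence $F^{\ast}\cA$ and $\cA$ lie in $\cC(X)$.
\begin{Not}
Let $M:=\Hol(\cA)$ and $R:=\omega(\cA)$. From $R\otimes_k\K\cong\cA_{\K}$ we obtain
\[R\cong k[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p),\]
and $M$ is a subgroup scheme of $\underline{\Aut}(R)$. Let $\fn\subset R$ be the maximal ideal, $P\subset M$ the stabilizer of the closed point of $\Spec R$, and $M_1\subset M$ the Frobenius kernel. We put $\fm:=\Lie M$ and $\fp:=\Lie P$.
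\end{Not}
The generic fiber of $\cA$ is a field. So $0$ and $R$ are the only $M$-stable ideals of $R$, and
\[\Spec R=M/P.\]
The Frobenius splitting enters in the following form.
\begin{Lem}\label{average}
Let $B$ be a finite dimensional commutative local $k$-algebra on which $M$ acts by automorphisms. Then there is an $M$-invariant linear form $B\rightarrow k$ which sends $1$ to $1$.
\end{Lem}
\begin{proof}
Let $\cB\in\langle\cA\rangle$ be the algebra with $\omega(\cB)=B$. For a large power $q$ of $p$, all $q$-th powers in $\cB_{\K}\cong B\otimes_k\K$ are scalars. So for a local section $b$ of $\cB$, the element $b^q$ lies in $k(X)$. It is integral over $\cO_X$, hence a section of $\cO_X$. Thus $b\mapsto(b^q)^{1/q}$ is an $\cO_X$-linear map $\cB\rightarrow\cO_X^{1/q}$. Composing it with an iterate of the splitting gives a morphism $\cB\rightarrow\cO_X$ which sends $1$ to $1$. Now apply $\omega$.
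\end{proof}
\begin{Prop}\label{smooth}
The group $P$ is smooth, $M=M_1P$, and the action of $\fm$ on $R$ is split.
\end{Prop}
\begin{proof}
Put $s=\dim\fm-\dim M$. We write $[G:G']$ for the length of a finite quotient $G/G'$, so that $[M_1M_{\red}:M_{\red}]=p^s$.

We first show $s\geq n$. Let $M'\subset M$ be defined by the ideal $\{f\in k[M]\mid f^p=0\}$. The Frobenius morphism identifies $M/M_1$ with $(M')^{(1)}$, and $M_1M_{\red}/M_1$ with $M_{\red}^{(1)}$. Hence $[M':M_{\red}]=[M:M_1M_{\red}]$, which gives $[M:M']=p^s$. The subgroup $P$ is defined by the functions $g\mapsto g(x_i)(0)$, whose $p$-th powers vanish. So $M'\subset P$ and $p^s\geq[M:P]=p^n$.

Next we find a torus of dimension at least $s$ in $\fm$. Put
\[B=k[M/M_{\red}],\qquad C=k[M_1M_{\red}/M_{\red}],\qquad S=M/M_1M_{\red}.\]
As $M_1$ is normal, $\fm$ kills $k[S]$. So $B/\fm B$ is an $M$-equivariant sheaf on $S$, and its fiber at the base point is $C/\fm C$. The class of $1$ is an invariant section, and it is nonzero by Lemma \ref{average}. An invariant section on a homogeneous space is determined by its value at the base point. Hence $1\notin\fm C$. Moreover, $0$ and $C$ are the only $\fm$-stable ideals of $C$, since $M_1$ is transitive on $\Spec C$. Thus the image of $\fm$ in $\Der_k(C)$ has a split action. As $\dim C=p^s$, Proposition \ref{split} shows that this image contains a torus of dimension $s$, spanned by the iterated $p$-th powers of one element. The high iterated $p$-th powers of a preimage of this element span a torus $\fs\subset\fm$ with $\dim\fs\geq s\geq n$.

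We claim that $\fs_0:=\fs\cap\fp$ is zero. Let $W=(\fn/\fn^2)^{\vee}$. Evaluation at the closed point embeds $\fm/\fp$ into $W$ as a $\fp$-module. Let $\lambda$ be an invariant form on $R$ with $\lambda(1)=1$. The radical of $\lambda(fg)$ is a proper $M$-stable ideal, hence zero. So $\lambda$ does not vanish on the socle $k\,x_1^{p-1}\cdots x_n^{p-1}$. An element of $\fp$ acts on the socle by $p-1$ times its trace on $\fn/\fn^2$. Therefore $\fp$ acts on $W$ with trace zero.

An element of $\fs_0$ which kills $W$ is both nilpotent and semisimple on $R$, so $\fs_0$ acts faithfully on $W$. It kills the subspace $\fs/\fs_0$, as $\fs$ is commutative. Hence it acts faithfully on $W/(\fs/\fs_0)$ by simultaneously diagonalizable endomorphisms of trace zero. If $\fs_0\neq0$, this gives
\[\dim\fs_0<n-\dim\fs+\dim\fs_0,\]
contrary to $\dim\fs\geq n$. This proves the claim.

Now $\fs$ embeds into $\fm/\fp\subset W$. So $\dim\fs=s=n$ and $\dim\fp=\dim\fm-n=\dim P$. Hence $P$ is smooth and equals $M_{\red}$. Finally $[M_1P:P]=p^n=[M:P]$, so that $M=M_1P$ and $C=R$.
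\end{proof}
From now on we identify $R$ with $k[\Lambda]$, where $\Lambda=\F_p^n$, and write
\[\fm=\ft\oplus\bigoplus_{m\neq0}\{z^m\partial_a\mid a\in N_m\}\]
according to Proposition \ref{split}.

\section{Logarithmic Forms and Cartier's Theorem}
We now pass from $M$ to the holonomy of the cotangent sheaf. Put $D:=\Lambda\otimes_{\F_p}k$ and embed it into $\Omega^1_R$ by $m\mapsto dz^m/z^m$. Then
\[\Omega_R^i=R\otimes_k{\textstyle\bigwedge^i}D,\qquad D\cong\Omega^1_R/\fn\Omega^1_R.\]
The de Rham differential is $z^m\otimes\eta\mapsto z^m\otimes(m\wedge\eta)$. For $m\neq0$ the summand belonging to $z^m$ is exact. Hence $H^{\bullet}(\Omega_R^{\bullet})=\bigwedge^{\bullet}D$ as algebras, and the class of a closed form is its coefficient of $z^0$.
\begin{Not}
Let $\rho:P\rightarrow\GL(D)$ be the action on $\Omega^1_R/\fn\Omega^1_R$, and let $H:=\rho(P)$. This group is smooth by Proposition \ref{smooth}. Let $\varphi:D\rightarrow D$ be the $p$-linear bijection which fixes $\Lambda$. We call a subspace of $D$ \emph{rational} if it is stable under $\varphi$, or equivalently if it is spanned by elements of $\Lambda$. For $m\neq0$ and $a\in N_m$ define
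\[E_{m,a}:D\rightarrow D,\qquad u\mapsto\langle u,a\rangle\,m.\]
\end{Not}
These endomorphisms have rank at most one, and $E_{m,a}^2=0$ because $\langle m,a\rangle=0$. The forms $u\in D$ are closed, so Cartan's formula for the Lie derivative gives
\begin{equation}\label{lie}
\ft\cdot u=0,\qquad(z^m\partial_a)\cdot u=z^m\otimes E_{m,a}(u).
\end{equation}
The element $(z^m-1)\partial_a$ lies in $\fp$, and by \eqref{lie} it acts on $D$ as $E_{m,a}$. Thus
\[E_{m,a}\in\Lie H.\]
The next Lemma is the equivariant form of Cartier's Theorem from \cite[\S5]{Sev12}, written in logarithmic coordinates.
\begin{Lem}\label{cartier}
An element $g\in P(k)$ acts on $H^1(\Omega_R^{\bullet})=D$ as $\varphi\rho(g)\varphi^{-1}$. That is, if $u\in D$ and $g(u)=\sum_mz^m\otimes u_m$, then
\[\sum_mu_m=\rho(g)u,\qquad u_0=\varphi\rho(g)\varphi^{-1}u.\]
\end{Lem}
\begin{proof}
The inverse Cartier operator $\Omega^1_R\rightarrow H^1(\Omega_R^{\bullet})$ is given by $f'\,df\mapsto[(f')^pf^{p-1}df]$, so it commutes with $g$. It kills $\fn\Omega_R^1$, and it sends $dz^m/z^m$ to the class of the same form. Hence it induces the map $\varphi$ from $\Omega_R^1/\fn\Omega^1_R=D$ to $H^1(\Omega_R^{\bullet})=D$.
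\end{proof}
\begin{Cor}\label{twist}
The group $\Hol(\Omega^1_X)$ is smooth. It is the subgroup of $\GL(D)$ obtained from $H$ by raising the matrix entries in a basis of $\Lambda$ to the $p$-th power.
\end{Cor}
\begin{proof}
The de Rham complex of $\cA$ over $\cO_X$ is $\cO_X$-linear, and it is built from the algebra $\cA$ by tensor products, kernels and cokernels. So it is a complex in $\langle\cA\rangle$, and $\omega$ takes it to $\Omega_R^{\bullet}$. By Cartier's Theorem \cite[Theorem 7.2]{Kat70} on the smooth locus, its first cohomology is $\Omega^1_X$. Hence $\Hol(\Omega^1_X)$ is the image of $M$ in $\GL(H^1(\Omega^{\bullet}_R))$. By Cartan's formula $\fm$, and hence $M_1$, acts trivially on cohomology. As $M=M_1P$, the image is that of the smooth group $P$. Its $k$-points are given by Lemma \ref{cartier}.
\end{proof}
Comparing the two formulas of Lemma \ref{cartier} restricts the action of $H^{\circ}$ on $D$. By a \emph{submodule} we mean an $H^{\circ}$-submodule. Submodules are stable under all $E_{m,a}$.
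\begin{Prop}\label{rational}
Let $U\subset D$ be a submodule.
\begin{enumerate}
\item The subspace $\varphi^{-1}U$ is a submodule.
\item If $U$ is rational, then $H^{\circ}$ acts trivially on $\det U$.
\item If $U'\subset U$ are rational submodules and all $E_{m,a}$ act as zero on $U/U'$, then $H^{\circ}$ acts trivially on $U/U'$.
\end{enumerate}
\end{Prop}
\begin{proof}
We have $\Spec R=M^{\circ}/P^{\circ}$. So $U$ is the fiber of an $M^{\circ}$-equivariant subbundle of $\Omega^1_R=R\otimes D$. This subbundle is $\ft$-stable and the $z^m$ are units, so it is generated by its intersection with $D$. Hence it equals $R\otimes U$. Let $g\in P^{\circ}(k)$.

(1) For $u\in U$ we have $g(u)\in R\otimes U$, and in particular $u_0\in U$. By Lemma \ref{cartier}, $U$ is stable under $\varphi\rho(g)\varphi^{-1}$.

(2) Let $i=\dim U$, and let $\eta\in\Omega_R^i$ span $\bigwedge^iU$. By \eqref{lie}, $z^m\partial_a$ sends $\eta$ to $\tr(E_{m,a}|_U)z^m\eta=0$. So $k\eta$ is the space of $\fm$-invariants of $R\eta$. As $g$ normalizes $\fm$, we get $g(\eta)=c\eta$ with $c\in k^{\times}$. Reducing modulo $\fn$ gives $c=\det(\rho(g)|_U)$. Passing to cohomology gives
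\[c=\det(\varphi\rho(g)\varphi^{-1}|_U)=c^p.\]
So the character $\det U$ of $H^{\circ}$ has finite image, and is trivial.

(3) By \eqref{lie}, the $\fm$-invariants of $R\otimes(U/U')$ are exactly $1\otimes(U/U')$. They are preserved by $g$. So for $u\in U$, all $u_m$ with $m\neq0$ lie in $U'$. By Lemma \ref{cartier}, $\rho(g)$ and $\varphi\rho(g)\varphi^{-1}$ agree on $U/U'$. That is, the matrix of $\rho(g)$ in a $\varphi$-fixed basis of $U/U'$ has entries in $\F_p$. As $H^{\circ}$ is smooth and connected, it acts trivially.
\end{proof}

\section{Composition Factors}
Choose a maximal chain of rational submodules
\[0=U_0\subset U_1\subset\cdots\subset U_l=D\]
and put $Q_j:=U_j/U_{j-1}$.
\begin{Prop}\label{factors}
The chain is a composition series for $H^{\circ}$. The image of $H^{\circ}$ in $\prod_j\GL(Q_j)$ is a product $\prod_jG_j$, where $G_j$ is trivial if $\dim Q_j=1$, and is $\SL(Q_j)$ or $\Symp(Q_j)$ otherwise.
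\end{Prop}
The proof rests on two Lemmas. The first one uses that the image of $E_{m,a}$ is a rational subspace.
\begin{Lem}\label{irreducible}
If $E_{m,a}$ acts nontrivially on $Q_j$, then $Q_j$ is irreducible, and $E_{m,a}$ acts as zero on $Q_i$ for all $i\neq j$.
\end{Lem}
\begin{proof}
The hypothesis means that $m\in U_j\setminus U_{j-1}$ and that $a$ does not vanish on $U_j$. As $E_{m,a}$ preserves $U_{j-1}$, the form $a$ vanishes on $U_{j-1}$. This gives the second claim.

Let $W\subset Q_j$ be a proper submodule. By Proposition \ref{rational}(1), all $W_i:=\varphi^{-i}W$ with $i\geq0$ are submodules. Their intersection is contained in its image under $\varphi^{-1}$, and their sum contains its image. As $\varphi$ preserves dimensions, both are $\varphi$-stable. By maximality of the chain, each of them is $0$ or $Q_j$.

So the intersection is $0$. The class of $m$ is nonzero and fixed by $\varphi$, so it lies in none of the $W_i$. Since $E_{m,a}W_i\subset W_i$, the form $a$ vanishes on each $W_i$. Hence the sum of the $W_i$ is not $Q_j$, and $W=0$.
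\end{proof}
\begin{Lem}\label{rank one}
Let $G\subset\prod_{j=1}^r\SL(W_j)$ be a smooth connected subgroup which is irreducible on each $W_j$. Assume that for each $j$, the space $\Lie G\cap\End(W_j)$ contains a nilpotent element of rank one. Then $G=\prod_jG_j$ with $G_j=\SL(W_j)$ or $G_j=\Symp(W_j)$.
\end{Lem}
\begin{proof}
The unipotent radical of $G$ acts trivially on each $W_j$, and a central torus acts by scalars of determinant one. So $G$ is semisimple. Choose a Borel subgroup with a maximal torus. Let $\mu_j$ and $\mu_j^{\ast}$ be the highest weights of $W_j$ and $W_j^{\vee}$. They are nonzero, as $\dim W_j\geq2$.

The lines in $\Lie G\cap\End(W_j)$ spanned by elements of rank one form a nonempty projective $G$-variety. By Borel's fixed point theorem, one of them is fixed by the Borel subgroup. Let $e_j=v\otimes v'$ span it. Then $v$ and $v'$ are highest weight vectors \cite[II.2]{Jan03}. So $e_j$ spans the root space of the dominant root
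\[\alpha_j=\mu_j+\mu_j^{\ast}.\]
Let $\Psi_j$ be the irreducible component of the root system which contains $\alpha_j$. Then $\mu_j$ is orthogonal to all other components. So only the simple factor of $G$ belonging to $\Psi_j$ acts nontrivially on $W_j$.

A dominant root is the highest root or the highest short root. By the tables in \cite{Bou68}, it is a fundamental weight with two exceptions. These are the highest root $\varpi_1+\varpi_d$ of $A_d$ for $d\geq1$ and the highest root $2\varpi_1$ of $C_d$ for $d\geq2$. Now $\alpha_j$ is a sum of two nonzero dominant weights. Hence it is the highest root of $\Psi_j$, and $W_j$ is the natural representation of $\SL_{d+1}$, its dual, or the natural representation of $\Symp_{2d}$.

If $\Psi_i=\Psi_j$, then $\alpha_i=\alpha_j$. So $e_i$ and $e_j$ are proportional, which forces $i=j$. Thus each simple factor of $G$ acts on exactly one $W_j$, with image $\SL(W_j)$ or $\Symp(W_j)$.
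\end{proof}
\begin{proof}[Proof of \ref{factors}]
If all $E_{m,a}$ act as zero on $Q_j$, then $H^{\circ}$ acts trivially on $Q_j$ by Proposition \ref{rational}(3). In this case $\dim Q_j=1$ by maximality of the chain. The remaining $Q_j$ are irreducible by Lemma \ref{irreducible}, and they have trivial determinant by Proposition \ref{rational}(2). Let $G$ be the image of $H^{\circ}$ in the product of their special linear groups. Then $\Lie G$ contains the images of all $E_{m,a}$. By Lemma \ref{irreducible}, $G$ satisfies the hypotheses of Lemma \ref{rank one}.
\end{proof}

\section{The Holonomy Group}
We can now state and prove the classification. Let $V=\omega(T_X)$.
\begin{Thm}\label{main}
Let $X$ be a normal projective $F$-split variety of dimension $n\geq2$ over an algebraically closed field of characteristic $p>0$, and let $L$ be ample with $K_X\cdot L^{n-1}=0$. Then $T_X$ is strongly semistable and $\Hol(X)$ is smooth.

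Let $V_1,\ldots,V_r$ be the nontrivial composition factors of $V$ under $\Hol(X)^{\circ}$, listed with multiplicity. Then
\[\Hol(X)^{\circ}\longrightarrow\GL(V_1)\times\cdots\times\GL(V_r)\]
has unipotent kernel and image $G_1\times\cdots\times G_r$, where each $G_j$ is $\SL(V_j)$ or $\Symp(V_j)$. If $T_X$ is polystable, then the kernel is trivial.
\end{Thm}
\begin{proof}
Strong semistability is Proposition \ref{semistable}. By Corollary \ref{twist}, $\Hol(X)$ is smooth and arises from $H\subset\GL(D)$ by applying the Frobenius automorphism of $k$ and dualizing. Both operations preserve the description in Proposition \ref{factors}. The kernel acts trivially on all quotients of a flag in $V$, so it is unipotent. If $T_X$ is polystable, then $V$ is semisimple under $\Hol(X)$, and under $\Hol(X)^{\circ}$ by Clifford's theorem. Then the kernel acts trivially on $V$.
\end{proof}
The kernel can be nontrivial. Surfaces with an action of $\mu_p$ also underlie the examples in \cite{PZ19}.
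\begin{Ex}
Let $p=2$, and let $X\subset\mathbb{P}^3$ be defined by
\[f=x_0^3x_1+x_1^4+x_2^3x_3+x_3^4+x_0x_1x_2x_3.\]
The lines $x_0=x_1=0$ and $x_2=x_3=0$ meet $X$ in finitely many points, all of them smooth. A singular point outside these lines satisfies $x_0^2=x_2x_3$ and $x_2^2=x_0x_1$. These equations define the union of the line $x_0=x_2=0$ and the curve $(1:t^2:t:t^{-1})$, on which $f$ restricts to $x_1^4+x_3^4$ and to $t^8+t^2+t^{-4}$. So $X$ has finitely many singular points and is normal, with $K_X\sim0$. It is $F$-split by Fedder's criterion \cite{Fed83}, since $x_0x_1x_2x_3$ occurs in $f$.

The vector field $x_2\,\partial/\partial x_2+x_3\,\partial/\partial x_3$ kills $f$ and gives a subobject $\cO_X\subset T_X$ with trivial quotient. Hence $\Hol(X)\subset\mathbb{G}_a$. If $\Hol(X)$ were finite, then $T_X$ would become trivial on a quasi-\'etale cover. Such a cover is \'etale over the smooth locus by purity, so the vector field could not vanish there. But it vanishes on the first two lines. Thus $\Hol(X)=\mathbb{G}_a$.
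\end{Ex}
In terms of sheaves, the Theorem is the counterpart of the decomposition of the tangent sheaf in \cite{GGK19}. We write $\gr E$ for the sum of the composition factors of an object $E\in\cC(X)$, and likewise for representations.
\begin{Cor}\label{sheaves}
There is a Galois quasi-\'etale cover $Y\rightarrow X$ with
\[\gr T_Y\cong\cO_Y^{\oplus b}\oplus E_1\oplus\cdots\oplus E_r,\]
where the $E_j$ are strongly stable and $\Hol(E_1\oplus\cdots\oplus E_r)=G_1\times\cdots\times G_r$. If $T_X$ is polystable, then $T_Y\cong\gr T_Y$. If $b=0$, then
\[H^0(X,\Sym^i\Omega_X^1)=H^0(X,\Sym^iT_X)=0\qquad\text{for all }i\geq1.\]
\end{Cor}
\begin{proof}
Take $Y$ with $\Hol(Y)=\Hol(X)^{\circ}$ from Lemma \ref{covers}, and let $E_j$ correspond to $V_j$. The sheaf $F^{e\ast}E_j$ is the subsheaf of $\Sym^{p^e}E_j$ generated by $p^e$-th powers. It corresponds to the $e$-th Frobenius twist of $V_j$, which is irreducible. So $E_j$ is strongly stable. The polystable case follows from the semisimplicity of $V$ under $\Hol(X)^{\circ}$.

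If $b=0$, then $\prod_jG_j$ has a dense orbit on $\gr V$ and on its dual. So there are no invariants in $\Sym^i(\gr V^{\vee})$ or $\Sym^i(\gr V)$ for $i\geq1$. These are the graded modules of invariant filtrations of $\Sym^iV^{\vee}$ and $\Sym^iV$, which therefore have no invariants either.
\end{proof}
The following definitions are those of \cite{GKP16}, without the condition on singularities and with divided powers in place of powers.
\begin{Def}
The variety $X$ is \emph{Calabi--Yau} if $K_X\sim0$ and $H^0(Y,\Omega^i_Y)=0$ for all $0<i<n$ and all quasi-\'etale covers $Y$. It is \emph{irreducible symplectic} if it has a $2$-form $\sigma$, nondegenerate on the smooth locus, whose divided powers span $\bigoplus_iH^0(Y,\Omega^i_Y)$ for all quasi-\'etale covers $Y$.
\end{Def}
\begin{Cor}\label{dichotomy}
Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item $X$ is Calabi--Yau if and only if $\Hol(X)=\SL_n$.
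\item $X$ is irreducible symplectic if and only if $\Hol(X)=\Symp_n$.
\item If $T_Y$ is stable for all quasi-\'etale covers $Y$ of $X$, then one of these covers is Calabi--Yau or irreducible symplectic.
\end{enumerate}
\end{Cor}
\begin{proof}
The group $\SL_n$ has invariants in $\bigwedge^iV^{\vee}$ only for $i=0,n$. For $\Symp_n$, choose a symplectic basis $e_1,f_1,e_2,f_2,\ldots$ of $V^{\vee}$. The invariants of the diagonal torus are spanned by the products of the forms $e_j\wedge f_j$. The products of a given degree are permuted transitively by permutation matrices in $\Symp_n$. So the invariants of $\Symp_n$ are spanned by the divided powers of the symplectic form. By Lemma \ref{covers}, a connected holonomy group does not change on covers. This proves the ``if'' parts of (1) and (2).

Let $X$ be Calabi--Yau or irreducible symplectic, and let $Y$ be a cover with $\Hol(Y)=\Hol(X)^{\circ}$. Suppose that $V^{\vee}$ has a $\Hol(Y)$-submodule of dimension $0<i<n$. By Theorem \ref{main} its determinant is trivial, so it gives a nonzero decomposable $i$-form on $Y$. In the first case there is no such form. In the second case it would be a multiple of a divided power of $\sigma$. Then the submodule would be stable under the symplectic group of $\sigma$, which is impossible. So $V$ is irreducible, and $\Hol(Y)$ is $\SL_n$ or $\Symp_n$.

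These groups agree for $n=2$, and for $n>2$ they are distinguished by the existence of a $2$-form on $Y$. Finally, the volume form of $X$ gives $\Hol(X)\subset\SL_n$ in the first case, and $\sigma$ gives $\Hol(X)\subset\Symp_n$ in the second. This completes (1) and (2).

In (3), $V$ is irreducible under $\Hol(X)^{\circ}$. So this group is $\SL_n$ or $\Symp_n$, and we apply (1) or (2) to the cover from Lemma \ref{covers}.
\end{proof}
\begin{Rem}
By Corollaries \ref{sheaves} and \ref{dichotomy}, an $F$-split variety which is Calabi--Yau or irreducible symplectic has a strongly stable tangent sheaf for every polarization. It has no vector fields and no symmetric differentials. This includes the characteristics $2$ and $3$. The splitting was used in Lemmas \ref{foliation} and \ref{average}, and we do not know whether Theorem \ref{main} holds for all non-uniruled varieties with numerically trivial canonical class.
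\end{Rem}

\begin{thebibliography}{GGK19}
\bibitem[BK08]{BK08} V. Balaji and J. Koll\'ar, \emph{Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008).
\bibitem[BP08]{BP08} V. Balaji and A. J. Parameswaran, \emph{An analogue of the Narasimhan--Seshadri theorem and some applications}, arXiv:0809.3765.
\bibitem[Bea83]{Bea83} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983).
\bibitem[BPS11]{BPS11} I. Biswas, A. J. Parameswaran and S. Subramanian, \emph{Essentially finite vector bundles on varieties with trivial tangent bundle}, Proc. Amer. Math. Soc. \textbf{139} (2011).
\bibitem[Bou68]{Bou68} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, 1968.
\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).
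\bibitem[Del90]{Del90} P. Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem[EY23]{EY23} S. Ejiri and S. Yoshikawa, \emph{Varieties in positive characteristic with numerically flat log cotangent bundle}, arXiv:2303.09894.
\bibitem[Eke87]{Eke87} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos. Pure Math. \textbf{46}, Part 2, Amer. Math. Soc., 1987.
\bibitem[Fed83]{Fed83} R. Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. \textbf{278} (1983).
\bibitem[GGK19]{GGK19} D. Greb, H. Guenancia and S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. \textbf{23} (2019).
\bibitem[GKP16]{GKP16} D. Greb, S. Kebekus and T. Peternell, \emph{Singular spaces with trivial canonical class}, Adv. Stud. Pure Math. \textbf{70} (2016).
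\bibitem[Hoc54]{Hoc54} G. Hochschild, \emph{Representations of restricted Lie algebras of characteristic $p$}, Proc. Amer. Math. Soc. \textbf{5} (1954).
\bibitem[Jan03]{Jan03} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[Kat70]{Kat70} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970).
\bibitem[KN65]{KN65} S. Kobayashi and T. Nagano, \emph{On filtered Lie algebras and geometric structures III}, J. Math. Mech. \textbf{14} (1965).
\bibitem[Lan04]{Lan04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).
\bibitem[Lan15]{Lan15} A. Langer, \emph{Generic positivity and foliations in positive characteristic}, Adv. Math. \textbf{277} (2015).
\bibitem[MS87]{MS87} V. B. Mehta and V. Srinivas, \emph{Varieties in positive characteristic with trivial tangent bundle}, Compositio Math. \textbf{64} (1987).
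\bibitem[PZ19]{PZ19} Zs. Patakfalvi and M. Zdanowicz, \emph{The weak Beauville--Bogomolov decomposition in characteristic $p\geq0$}, arXiv:1912.12742.
\bibitem[PZ21]{PZ21} Zs. Patakfalvi and M. Zdanowicz, \emph{Ordinary varieties with trivial canonical bundle are not uniruled}, Math. Ann. \textbf{380} (2021).
\bibitem[SSV24]{SSV24} V. Serganova, A. Sherman and D. Vaintrob, \emph{Sylow theorems for supergroups}, arXiv:2404.11077.
\bibitem[Sev12]{Sev12} M. Severitt, \emph{The Grothendieck ring of the structure group of the geometric Frobenius morphism}, arXiv preprint, 2012.
\bibitem[Skr02]{Skr02} S. Skryabin, \emph{Invariants of finite group schemes}, J. London Math. Soc. \textbf{65} (2002).
\bibitem[Sun08]{Sun08} X. Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. \textbf{173} (2008).
\end{thebibliography}

\end{document}
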